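# Edge states in honeycomb structures: arbitrary directions and the no-fold conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fefferman, Lee-Thorp and Weinstein constructed edge states for honeycomb Schrödinger operators with a domain wall under two restrictions: the edge is rational, and a spectral no-fold condition holds. For analytic walls we treat the removal of each restriction. When the bulk gap opens, the edge conducts in every direction, with no arithmetic condition. It carries exact edge states and absolutely continuous spectrum, and transport is ballistic. In Diophantine directions the edge spectrum is generically nowhere dense. When another band crosses the Dirac energy transversally, we prove their conjecture: the edge state becomes a resonance, of exponentially small width, and generically no true edge state remains.

## 1. Results

### Setting

Let $\Lambda=\mathbb Zv_1\oplus\mathbb Zv_2$ be the triangular lattice and $V$ a honeycomb potential. Assume that $H_0=-\Delta+V$ has a Dirac point $(K,E_\star)$ in the sense of [FLW1, §3]. Thus $K\cdot v_1=-K\cdot v_2=2\pi/3$, and two bands meet at $K$ in a cone of slope $\nu>0$, with Bloch waves $\Phi_1,\Phi_2$. We write $\langle f\rangle$ for the mean value and normalize $\langle|\Phi_j|^2\rangle=1$.

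Let $W$ be smooth, real, odd and $\Lambda$-periodic, with $\vartheta=\langle W|\Phi_1|^2\rangle\neq0$. The wall $\kappa$ is bounded and holomorphic in a strip around $\mathbb R$, real on $\mathbb R$, and tends to $\pm1$ at $\pm\infty$. An example is $\tanh$.

For an edge with unit normal $n$ and unit tangent $\tau$, put $x_\perp=n\cdot x$ and $x_\parallel=\tau\cdot x$. We study
$$H=H_0+\delta\big[\kappa(\zeta)W(x)+Y(x,\zeta)\big],\qquad \zeta=\delta(x_\perp+y).$$
The model of [FLW1] is the case $Y=0$, $y=0$. The optional edge potential $Y$ belongs to the space $\mathcal Y$, with the sup norm, of bounded continuous functions that are $\Lambda$-periodic in $x$, holomorphic in $\zeta$ in the strip, real for real $\zeta$, and vanish as $|\operatorname{Re}\zeta|\to\infty$.

The Dirac operator $\mathcal D=-i\nu\sigma_3\partial_\zeta+\vartheta\kappa\sigma_1$ has a simple isolated eigenvalue $0$. Its normalized profile is $\chi(\zeta)=\mathrm{const}\cdot\exp(-|\vartheta|\nu^{-1}\int_0^\zeta\kappa)$. Let $\mu_1$ be the distance from $0$ to the rest of its spectrum. Fix $0<\mu<\mu_1$ and set
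$$I=(E_\star-\delta\mu,\ E_\star+\delta\mu).$$
If $\kappa=\tanh(\beta\zeta)$ with $\nu\beta\ge|\vartheta|$, then $\mu_1=|\vartheta|$, so $I$ can be almost the whole bulk gap.

### Previous results

*Rational edges.* Edge states were constructed in [FLW1] under the no-fold condition. Drouot [D] and Drouot–Weinstein [DW] characterized all of them near the Dirac point.

*Irrational edges.* Hempel–Kohlmann [HK] and Gontier [G] proved gap filling for certain sharp junctions and terminations, without identifying the spectral type. Absolutely continuous edge spectrum is known for lattice Hall insulators [BW]. That argument needs a nonzero Chern number, whereas $H$ is real.

Amenoagbadji and Weinstein [AW] recently asked what the generalized states of an irrational edge are. For a variant of $H$ that breaks time reversal, they prove a resolvent expansion and construct approximate states. They announce exact states at a dense set of energies for Diophantine slopes. For $H$ itself I know of no earlier construction of an edge state along an irrational edge.

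*Failure of the no-fold condition.* It is conjectured in [FLW1, §1.4] that $H$ then has long-lived edge quasi-modes but generically no protected edge states. For a waveguide model, Qiu and Zhang [QZ] constructed a mode that is resonant or bound according to whether a certain coupling is nonzero or zero.

### Edges in every direction

Label the basis so that $|n\cdot v_1|\ge|n\cdot v_2|$ and put $\alpha=n\cdot v_2/n\cdot v_1$. We call $n$ rational or Diophantine if $\alpha$ is. Assume:

**(N)** $E_\star$ is a Bloch eigenvalue of $H_0$ only at $\pm K$.

This is the omnidirectional no-fold condition, also assumed in [AW]. It holds in the strong binding regime [FLW2].

**Theorem 1.** *Assume (N). There are $\delta_0,\epsilon_0,b,c>0$ such that the following holds for $0<\delta<\delta_0$, $\|Y\|<\epsilon_0$, every direction $n$ and every $y\in\mathbb R$. Let $H$ act on $L^2(\mathbb R^2)$ and put $\Sigma=\sigma(H)\cap I$.*

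*(a) Every component of $I\setminus\Sigma$ has length at most $e^{-c/\delta}$. Moreover $|\Sigma|/|I|\to1$ as $\delta\to0$, uniformly in $n,y,Y$.*

*(b) For almost every $E\in\Sigma$, the equation $H\psi=E\psi$ has independent solutions $\psi,\bar\psi$ with $|\psi|\le Ce^{-b\delta|x_\perp|}$. If $n$ is Diophantine, one can take $\psi=e^{ik\cdot x}F(x,x_\perp)$, with $k\in\mathbb R^2$ and $F$ continuous and $\Lambda$-periodic in its first argument.*

*(c) The absolutely continuous part of $H$ in $I$ is unitarily equivalent to multiplication by $E$ on $L^2(\Sigma;\mathbb C^2)$. There is no singular spectrum in $I$ for almost every $y$, and for every $y$ if $n$ is rational.*

*(d) The operator $e^{b\delta|x_\perp|}1_I(H)$ is bounded, so waves remain at the edge for all time. Every absolutely continuous state $\psi\in\operatorname{Ran}1_I(H)$ escapes along the edge ballistically:*
$$\lim_{\beta\downarrow0}\ \limsup_{T\to\infty}\frac1T\int_0^T\|1_{|x_\parallel|\le\beta T}\,e^{-itH}\psi\|^2dt=0.$$

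*(e) If $n$ is Diophantine and $\delta<\delta_0(n)$, then $\Sigma$ is nowhere dense for a residual set of $Y$ in the ball $\|Y\|<\epsilon_0$.*

The first assertion of (c) survives the addition of any bounded, real, compactly supported potential, however large. The resolvent then changes by a trace class operator, and the Kuroda–Birman theorem applies.

### The no-fold conjecture

Now let $Y=0$, $y=0$, and let the edge be rational. For this theorem, $(v_1,v_2)$ is a basis of $\Lambda$ with $v_2$ along the edge. We let $H$ act on functions that satisfy $u(x+v_2)=e^{iK\cdot v_2}u(x)$ and are square integrable on the cylinder $\mathbb R^2/\mathbb Zv_2$.

The relevant quasi-momenta form the circle $K+\mathbb Rn$ in $\mathbb R^2/\Lambda^*$. It contains $p\in\{1,2\}$ of the points $\pm K$. Assume:

**(F)** $E_\star$ is a Bloch eigenvalue at exactly $m\ge1$ further points $k_1,\dots,k_m$ of this circle. At each it is simple, with normalized Bloch wave $\phi_j$ and slope $c_j\ne0$ in the direction $n$.

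This is the transversal failure of the no-fold condition. The restriction $m\ge1$ is needed, since for $m=0$ true edge states exist even when $p=2$ [DW].

Assume also that $\kappa\mp1=O(e^{-a_0|\operatorname{Re}\zeta|})$ at the two ends of the strip. Let $\mathcal K$ be the Banach space of holomorphic functions $\kappa_1$ on the strip, real on $\mathbb R$, with norm $\sup e^{a_0|\operatorname{Re}\zeta|}|\kappa_1|$.

Put $\epsilon_j=\operatorname{sgn}c_j$ and $\omega_j=(1+\epsilon_j\tanh)/2$. The wave $\phi_j$ continues to a Bloch solution $\phi_j^E$ of $(H_0+\epsilon_j\delta W-E)\phi=0$ on the cylinder. Fix a small $a>0$. We call $E$ a *resonance* if $(H-E)u=0$ has a nonzero outgoing solution
$$u=u_0+\delta^{1/2}\sum_j\beta_j\,\omega_j(\delta x_\perp)\phi_j^E,\qquad \cosh(a\delta x_\perp)u_0\in H^2.\tag{1}$$

**Theorem 2.** *Assume (F).*

*(a) For small $\delta$ there are exactly $p$ resonances, with multiplicity, in $\{\operatorname{Re}E\in I,\ |\operatorname{Im}E|<c\delta\}$. They satisfy*
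$$E=E_\star+o(\delta),\qquad -e^{-c/\delta}\le\operatorname{Im}E\le0.$$
*The localized part $u_0$ is to leading order the two-scale state of [FLW1], or a combination of the two such states if $p=2$. It satisfies*
$$\|e^{-itH}u_0-e^{-it\operatorname{Re}E}u_0\|\le |t|\,e^{-c/\delta}\|u_0\|.$$

*(b) For $W$ in an open dense set there are $\delta_0,\epsilon_0>0$ with the following property. For each $\delta<\delta_0$, and all $\kappa_1$ in an open dense subset of the ball $\|\kappa_1\|_{\mathcal K}<\epsilon_0$, the operator with wall $\kappa+\kappa_1$ has no eigenvalue in $I$, and its $p$ resonances have $\operatorname{Im}E<0$.*

Part (a) holds for every admissible wall, which is the meaning of topological protection in [FLW1].

**Scope.** Analyticity of the wall is used throughout. Higher Dirac branches, when present, lie outside $I$. Singular spectrum for a null set of offsets $y$ is not excluded.

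**Method.** We make the position of the wall a complex parameter. Because the wall varies slowly, everything is holomorphic in this parameter on a disc of radius of order $1/\delta$. Because of the lattice, everything is also periodic in it up to a phase. Together these facts make the coupling between different quasi-momenta exponentially small. Under (N), the PDE then reduces exactly to a one-frequency $SL(2,\mathbb R)$ cocycle that is exponentially close to a rotation.

## 2. The Dirac limit

In this section $Y=0$ and $y=0$. We treat together the plane under (N), where $q=2$, and the cylinder under (F), where $q=1$. On the cylinder, cross-sections have mass one, and functions of the slow variable $X=\delta x$ depend only on $X_\perp$.

Let $(\Phi_j)$ list all the Bloch waves at energy $E_\star$. These are $\Phi_1,\Phi_2$, their conjugates if $-K$ is present, and the $\phi_j$ on the cylinder. Define
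$$\Gamma(\xi)_{ij}=\langle\bar\Phi_i(-2i\xi\cdot\nabla)\Phi_j\rangle,\quad \mathbf W_{ij}=\langle\bar\Phi_iW\Phi_j\rangle,\quad \mathbf D=\Gamma(-i\nabla_X)+\kappa(X_\perp)\mathbf W.$$
The operator $\mathbf D$ is elliptic and has one diagonal block for each quasi-momentum.

* On the $K$ block, $\Gamma(\tau)/\nu$, $\Gamma(n)/\nu$ and $\mathbf W/\vartheta$ are anticommuting Hermitian involutions [FLW1, §6]. The transverse part of $\mathbf D$ is therefore equivalent to $\mathcal D$. Its kernel is spanned by $\chi e_+$ for a unit vector $e_+$. Since $\Gamma(\tau)$ anticommutes with it, $\Gamma(\tau)e_+=\pm\nu e_+$.
* The $-K$ block is the complex conjugate, with zero mode $\chi e_-$ and the opposite sign. On the plane we exchange $K$ and $-K$ if necessary, so that $\Gamma(\tau)e_\pm=\pm\nu e_\pm$.
* The $k_j$ block is $-ic_j\partial_\zeta$. Indeed $|\phi_j|^2$ is even, by simplicity and the symmetry $u\mapsto\bar u(-x)$, so $\langle W|\phi_j|^2\rangle=0$.

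Let $\Psi_\pm=\sum_j(e_\pm)_j\Phi_j$, with $\Psi_-=\bar\Psi_+$.

Let $\Pi$ be the Fourier cutoff to $|\xi|\le\delta^{-1/2}$, and set
$$J\mathbf u(x)=\delta^{q/2}\sum_j\Phi_j(x)(\Pi\mathbf u_j)(\delta x).$$
For small $\delta$ we have $J^*J=\Pi$, because the nonzero frequencies of $\bar\Phi_i\Phi_j(X/\delta)$ have size at least $c/\delta$.

If $f$ is smooth and periodic up to a Bloch phase, then $f-\langle f\rangle$ is the divergence of a bounded field. Hence
$$\Big|\int\big(f(X/\delta)-\langle f\rangle\big)h(X)\,dX\Big|\le C\delta\|\nabla h\|_{L^1}.\tag{2}$$

Write $E=E_\star+\delta z$ with $z$ bounded. For a real function $s(X)$ whose derivatives of order at least one are bounded, put
$$P_\delta=\delta^{-1}e^{-s(\delta x)}(H-E)e^{s(\delta x)},\qquad \mathbf P=e^{-s}(\mathbf D-z)e^{s}.$$
The next lemma is a weighted form of the Dirac approximation in [D, DW].

**Lemma 3.** *For $u\in H^2$ and $\mathbf u=J^*u$,*
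$$\|u-J\mathbf u\|+\|\mathbf P\mathbf u-J^*P_\delta u\|_{H^{-1}}\le C\delta^{1/2}\big(\|u\|+\|P_\delta u\|\big).$$

*Proof.* Normalize $\|u\|+\|P_\delta u\|=1$. We have
$$P_\delta=\delta^{-1}(H_0-E_\star)-2(\nabla s)(\delta x)\cdot\nabla+\kappa W-z+O(\delta),$$
where the remainder is a multiplication operator. Ellipticity gives $\|u\|_{H^2}\le C$ and $\|(H_0-E_\star)u\|\le C\delta$.

Decompose $u$ into periodic Bloch components $u_k$. If $k$ is farther than $\delta^{1/2}$ from the quasi-momenta of the $\Phi_j$, then $\|(H_0(k)-E_\star)u_k\|\ge c\delta^{1/2}\|u_k\|$, by the cone condition and (N) or (F). If $k$ is within $\delta^{1/2}$ of such a point $k_0$, then $JJ^*$ acts as the projection $\pi$ onto $\ker(H_0(k_0)-E_\star)$, and
$$\|(1-\pi)u_k\|\le C\|(H_0(k)-E_\star)u_k\|+C\delta^{1/2}\|u_k\|_{H^1}.$$
This proves the bound on $u-J\mathbf u$.

Next let $\|\mathbf g\|_{H^1}=1$ and $g=\Pi\mathbf g$. Since $\|g\|_{H^2}\le C\delta^{-1/2}$,
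$$P_\delta^*J\mathbf g=\delta^{q/2}\sum_j\big[-2\nabla\Phi_j\cdot\nabla g_j+(2\nabla s\cdot\nabla\Phi_j+(\kappa W-\bar z)\Phi_j)g_j\big]+O_{L^2}(\delta^{1/2}),$$
with slow functions evaluated at $\delta x$. This is bounded in $L^2$. Up to errors $O(\delta^{1/2})$ we therefore have
$$\langle u,P_\delta^*J\mathbf g\rangle\approx\langle J\mathbf u,P_\delta^*J\mathbf g\rangle\approx\langle\mathbf u,\mathbf P^*\Pi\mathbf g\rangle\approx\langle\mathbf u,\mathbf P^*\mathbf g\rangle.$$
The second step is (2), with $\|\nabla h\|_{L^1}\le C\delta^{-1/2}$. In the third, the first-order part of $\mathbf P^*$ commutes with $\Pi$, and $\|(1-\Pi)\mathbf g\|\le\delta^{1/2}$. ∎

**Lemma 4.** *Let $h_\delta:\mathbb C^{j}\to L^2$ and $\ell_\delta:L^2\to\mathbb C^{k}$ be uniformly bounded, with $J^*h_\delta\to h$ and $\ell_\delta J\to\ell$ in norm. Here $j,k\ge0$. Put*
$$\mathcal P_\delta=\begin{pmatrix}P_\delta&h_\delta\\ \ell_\delta&0\end{pmatrix},\qquad \mathcal P=\begin{pmatrix}\mathbf P&h\\ \ell&0\end{pmatrix}.$$
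*If $\mathcal P$ is invertible, then for small $\delta$ so is $\mathcal P_\delta$, with uniformly bounded inverse. If $\mathcal P^{-1}(0,e)=(\mathbf u,\beta)$, then $\mathcal P_\delta^{-1}(0,e)=(J\mathbf u,\beta)+o(1)|e|$.*

*Proof.* By duality, $\mathcal P^{-1}$ is bounded from $H^{-1}\oplus\mathbb C^k$ to $L^2\oplus\mathbb C^j$. If $\mathcal P_\delta(u,\beta)=(f,e)$, Lemma 3 gives
$$\mathcal P(J^*u,\beta)=(J^*f,e)+o(1)\big(\|u\|+|\beta|+\|f\|\big)$$
in $H^{-1}\oplus\mathbb C^k$, and the same error bound for $u-JJ^*u$. Hence $\|u\|+|\beta|\le C(\|f\|+|e|)$, and the asymptotic formula follows. The adjoint $\mathcal P_\delta^*$ has the same form, so it too is bounded below. ∎

Both lemmas are uniform in $z$ on compact sets. On the plane they are also uniform in $n$, since the limit problems for different $n$ are equivalent by a rotation and a constant unitary matrix.

**Lemma 5.** *Let $f$ be holomorphic and $O(1)$ on $|\theta|<r/\delta$. Suppose $f(\theta+1)=e^{i\beta}f(\theta)$ with $|\operatorname{Im}\beta|\le1$. On $|\theta|\le2$, the function $f$ is constant up to $O(e^{-c/\delta})$ if $\beta=0$. It is $O(e^{-c/\delta})$ if $\operatorname{Re}\beta$ stays at a fixed positive distance from $2\pi\mathbb Z$.*

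*Proof.* Expand $f=\sum_lf_le^{i(\beta+2\pi l)\theta}$. Moving the integral defining $f_l$ to $\operatorname{Im}\theta=\pm r/(2\delta)$ gives $|f_l|\le C\exp(-|\operatorname{Re}\beta+2\pi l|\,r/(2\delta))$. ∎

## 3. Exact reduction to a cocycle

Assume (N). We have $|n\cdot v_1|\ge1/2$. Orient $\tau$ so that $v_2-\alpha v_1=d\tau$ with $\sqrt3/2\le d\le\sqrt3$. Let $H_\theta$ be $H$ with $y=\theta\,n\cdot v_1$, and let $T_vu=u(\cdot+v)$. Then
$$T_{v_1}H_\theta=H_{\theta+1}T_{v_1},\qquad T_{v_2}H_\theta=H_{\theta+\alpha}T_{v_2}.\tag{3}$$
Fix $a>0$ with $\mu+3\nu a<\mu_1$, and put $w=\cosh(a\delta x_\parallel)$. In this section, $o(1)$ refers to $\delta+\|Y\|\to0$.

**Proposition 6.** *Let $\delta+\|Y\|$ be small, $|\operatorname{Re}z|\le\mu+\nu a$, $|\operatorname{Im}z|\le\nu a/2$ and $|\operatorname{Im}\theta|\le1$. Uniformly in $n$, the following holds.*

*(i) $H_\theta-E:e^{\pm a\delta x_\parallel}H^2\to e^{\pm a\delta x_\parallel}L^2$ has an inverse $G_\pm$.*

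*(ii) The solutions of $H_\theta u=Eu$ in $wH^2$ form a two-dimensional space. It has a basis $U=(u_+,u_-)$ with $\cosh(2b\delta x_\perp)u_\pm\in wH^2$. On $w^{-1}L^2$,*
$$G_+-G_-=i\gamma_0U\sigma_3U^\sharp,\qquad U^\sharp f=\Big(\int u_-f,\int u_+f\Big)^T,\quad\gamma_0=\pm1.$$

*(iii) $T_{v_1}U(\theta)=U(\theta+1)$ and $T_{v_2}U(\theta)=U(\theta+\alpha)A(\theta)$, where $A$ is $1$-periodic and $\det A=1$.*

*(iv) $A=e^{i\varphi(E)\sigma_3}+O(e^{-c/\delta})$, with $\varphi'=d/\nu+o(1)$.*

*These objects are holomorphic in $(E,\theta)$ and smooth in $Y$. For real $(E,\theta)$ we have $u_-=\bar u_+$, $U^\sharp=U^*$, $G_+^*=G_-$, $\varphi\in\mathbb R$ and $A\in SU(1,1)$.*

*Proof.* **The limit problem.** The subspaces $L^2(\mathbb R_{X_\parallel})\otimes\chi e_\pm$ reduce $\mathbf D$, which acts on them as $\mp i\nu\partial_\parallel$. On their orthogonal complement, anticommutation gives $\mathbf D^2\ge\mu_1^2$. So for $s=s(X_\parallel)$ with $|s'|\le a$, the operator $\mathbf P=\mathbf D-is'\Gamma(\tau)-z$ is invertible on that complement.

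Solving the two scalar equations shows that $\mathbf P$ is invertible for $s=\pm aX_\parallel$. For $s=\log\cosh aX_\parallel$ it is onto, with kernel spanned by $e^{-s}e^{\pm izX_\parallel/\nu}\chi e_\pm$.

**A basis of solutions.** For $x_0\in\mathbb C^2$ define $\ell^{x_0}:wL^2\to\mathbb C^2$ by
$$\ell^{x_0}_\pm u=\delta\int e^{-\delta^2(x+x_0)\cdot(x+x_0)}\,\overline{\Psi_\pm}\,u\,dx.$$
A change of variables gives
$$\ell^{x_0+v}T_v=e^{iK\cdot v\,\sigma_3}\ell^{x_0}\qquad(v\in\Lambda).\tag{4}$$
By (2), $\ell^0$ has a limit in the sense of Lemma 4. This limit is bijective on $\ker\mathbf P$, because $\int e^{-X\cdot X}e^{\pm izX_\parallel/\nu}\chi\,dX\ne0$. For $\theta=0$ and $Y=0$, Lemma 4 therefore gives (i) and the uniform invertibility of
$$\big(\delta^{-1}(H_\theta-E),\ \ell^{\theta v_1}\big):wH^2\to wL^2\oplus\mathbb C^2.$$

Changing $\theta$ and $Y$ perturbs these rescaled operators by $O(|\delta\theta|+\|Y\|)$. They thus remain uniformly invertible for small $Y$ and complex $|\theta|<r/\delta$, with $r>0$ fixed. By (3) and (4), they are invertible on all integer translates of this disc.

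Hence $\ell^{\theta v_1}$ maps the solution space bijectively onto $\mathbb C^2$. Call its inverse $\tilde U(\theta)$. Replacing $w$ by $w/\cosh(2b\delta x_\perp)$ perturbs the conjugated operators by $O(b)$. For small $b$ we therefore find two solutions in the smaller space, which proves the decay in (ii).

**The transfer matrix.** Put $\Omega^\theta=e^{i\theta K\cdot v_1\sigma_3}$ and $\Omega=\Omega^1$. By (3) and (4),
$$T_{v_1}\tilde U(\theta)=\tilde U(\theta+1)\Omega,\qquad T_{v_2}\tilde U(\theta)=\tilde U(\theta+\alpha)\tilde A(\theta),$$
where
$$\tilde A(\theta)=e^{iK\cdot v_2\sigma_3}\,\ell^{\theta v_1-d\tau}\,\tilde U(\theta)=e^{iK\cdot v_2\sigma_3}(1+O(\delta))\qquad(|\theta|<r/\delta).$$
Since translations commute, $\tilde A(\theta+1)=\Omega\tilde A(\theta)\Omega^{-1}$. Thus the diagonal entries are periodic, and the off-diagonal entries have multipliers $e^{\pm4\pi i/3}$. By Lemma 5, on $|\theta|\le2$ the matrix $\tilde A/\sqrt{\det\tilde A}$ is within $O(e^{-c/\delta})$ of a constant $e^{i\tilde\varphi(E)\sigma_3}$. We may take $e^{2i\tilde\varphi}=\tilde A_{11}(0)/\tilde A_{22}(0)$.

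To compute $\tilde\varphi$, expand the Gaussian in $\ell^{-d\tau}$ to first order in $\delta$. Insert the limit of $\tilde U(0)$ from Lemma 4 and integrate by parts. This gives
$$\tilde A(0)=e^{iK\cdot v_2\sigma_3}\big(1+i\delta d\,z\sigma_3/\nu+\delta\,o(1)\big).$$
All estimates hold on a slightly larger $z$-rectangle, so Cauchy's inequality gives $\tilde\varphi'=d/\nu+o(1)$.

**The Wronskian.** The operator $H_\theta-E$ is symmetric for the bilinear pairing $\int fg$, so $G_+^T=G_-$. Thus $G_+-G_-$ is antisymmetric, and its range consists of solutions in $wH^2$.

This operator is nonzero. Indeed, let $u$ be a solution and $\omega(x_\parallel)$ a smooth step from $0$ to $1$ with compactly supported derivative. Then $f=[H_\theta,\omega]u$ satisfies $G_+f=\omega u$ and $G_-f=(\omega-1)u$. It follows that
$$G_+-G_-=i\gamma\,\tilde U\sigma_3\tilde U^\sharp$$
for a holomorphic, nowhere vanishing scalar $\gamma(E,\theta)$.

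For real parameters, uniqueness gives $\tilde u_-=\overline{\tilde u_+}$. The operators $G_\pm$ are then real, so $\gamma$ is real. Let $\gamma_0$ be its sign. Translation covariance gives $\gamma(\theta+1)=\gamma(\theta)$ and $\gamma(\theta+\alpha)=\gamma(\theta)\det\tilde A(\theta)$. All the assertions now hold with
$$U=\sqrt{\gamma_0\gamma}\;\tilde U\,\Omega^\theta,\qquad A=\frac{\Omega^{-\theta-\alpha}\tilde A\,\Omega^\theta}{\sqrt{\det\tilde A}},\qquad\varphi=\tilde\varphi-\alpha K\cdot v_1.\qquad∎$$

## 4. Proof of Theorem 1(a)–(d)

### Known results on cocycles

Identify $SU(1,1)$ with $SL(2,\mathbb R)$, so that the matrices $e^{i\varphi\sigma_3}$ are the rotations. Write $A_j(\theta)$, $j\in\mathbb Z$, for the iterates over $\theta\mapsto\theta+\alpha$, and $\rho$ for the fibered rotation number. We abbreviate "uniformly hyperbolic" to UH. A real UH cocycle has $2\rho\in\mathbb Z+\alpha\mathbb Z$. A cocycle that is not UH has a nonzero bounded orbit.

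Let $\alpha$ be irrational, and let $A$ be a real analytic cocycle within $\eta$ of a constant rotation on $|\operatorname{Im}\theta|\le1$. We use the following theorems, in which conjugacies may be $2$-periodic.

* **(A)** [Av]. The Lyapunov exponent of $A(\cdot+it)$ is even, convex and piecewise affine in $t$, with slopes in $2\pi\mathbb Z$. If it is positive and constant near $t=0$, then $A$ is UH.
* **(B)** [HY; YZ, Theorem 1.4]. If $\eta$ is below an absolute constant and $\rho$ lies in a full-measure set depending on $\alpha$, then $A$ is analytically conjugate to a cocycle of rotations. If $\alpha$ is also Diophantine, the rotation can be taken constant.
* **(C)** [AFK, Theorem 1.3]. For each $\varepsilon>0$ there are $\eta(\varepsilon)>0$, independent of $\alpha$, and sets $\mathcal Q_\alpha\subset\mathbb R/\mathbb Z$ of measure at least $1-\varepsilon$, with this property. If $\eta<\eta(\varepsilon)$ and $\rho\in\mathcal Q_\alpha$, then $A$ is conjugate to rotations by a map within $\varepsilon$ of the identity.
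* **(D)** [El; see Kr, Theorem 1.1]. If $\alpha$ is Diophantine, $\eta<\eta(\alpha)$ and $2\rho\in\mathbb Z+\alpha\mathbb Z$, then $A$ is smoothly conjugate to a constant.

Steps 1–4 adapt ideas from one-dimensional spectral theory and monotonic cocycles [DS, AK] to the PDE.

By (3) we may assume $\theta\in[0,1)$. Let $\Theta\subset\mathbb R/\mathbb Z$ be its orbit closure, with invariant probability measure $d\theta$. We consider $A$ over $\Theta$. The spectrum of $H_\theta$ is constant on $\Theta$, by (3) and norm continuity. Constants may now depend on $\delta$, except in the proof of (a) and in bounds of the form $O(e^{-c/\delta})$.

Let $\mathcal S_j=\{jd\le x_\parallel<(j+1)d\}$. Since $jv_2-kv_1=jd\tau+(j\alpha-k)v_1$, Proposition 6 gives
$$\|\cosh(2b\delta x_\perp)\,U(\theta)\xi\|_{H^2(\mathcal S_j)}\le C|A_j(\theta)\xi|\qquad(\xi\in\mathbb C^2).\tag{5}$$
Let $\mathcal B$ be the set of $E\in I$ for which $\sup_{j,\,\theta\in\Theta}\|A_j\|<\infty$.

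### Step 1: complex energies

Write $A^{-1}\partial_EA=i\sigma_3S$. For real $E$, the matrix $S=\varphi'+O(e^{-c/\delta})$ is Hermitian and positive, and $A$ preserves $Q(\xi)=|\xi_2|^2-|\xi_1|^2$. So for small $\epsilon>0$,
$$Q\big(A(E+i\epsilon)\xi\big)\ge Q(\xi)+c\epsilon|\xi|^2.\tag{6}$$
By the cone criterion, $A(E+i\epsilon)$ is UH, with unstable direction in $\{Q>0\}$.

Let $P^s$ be the projection onto the stable direction along the unstable one. Summing (6) along the orbit of a stable unit vector $\xi$ gives $-Q(\xi)\ge c\epsilon\sum_{j\ge0}|A_j\xi|^2$. The angle between the two directions is at least $c|Q(\xi)|$. Therefore
$$\|P^s\|\le C/\epsilon\ \text{ always},\qquad \|P^s\|\le C_E\ \text{ if }E\in\mathcal B.\tag{7}$$
For the second bound, perturbing the bounded products gives $\|A_j(E+i\epsilon)\|\le C_Ee^{C_E\epsilon j}$, and $|A_j\xi|\ge\|A_j\|^{-1}$. Negative $\epsilon$ is treated with $-Q$.

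### Step 2: the resolvent

Let $E$ be nonreal with $A(E)$ UH. For $f\in w^{-1}L^2$ put $\xi=i\gamma_0\sigma_3U^\sharp f$. Then
$$G_-f+UP^s\xi=G_+f-U(1-P^s)\xi.$$
By (5), the left side is in $H^2$ on $x_\parallel>0$, and the right side is in $H^2$ on $x_\parallel<0$. So this function is $R(E)f$, where $R(E)=(H_\theta-E)^{-1}$. Thus
$$R=\tfrac12(G_++G_-)+UMU^\sharp,\qquad M=i\gamma_0\big(P^s-\tfrac12\big)\sigma_3.\tag{8}$$
The first term is holomorphic, and symmetric for real $E$. Hence, for real $E$ and $M=M(E+i\epsilon)$,
$$\operatorname{Im}\langle f,R(E+i\epsilon)f\rangle=\big\langle U(E)^*f,(\operatorname{Im}M)U(E)^*f\big\rangle+O(\epsilon\|M\|)\|wf\|^2.\tag{9}$$

If $A(E)$ is UH at a real $E$, then (8) continues holomorphically through $E$, so $E\notin\Sigma$.

Conversely, a bounded orbit gives a solution $u=U\xi$ at some point of $\Theta$. By (5), the function $u_\epsilon=u/\cosh(\epsilon x_\parallel)$ satisfies
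$$\|(H_\theta-E+i\epsilon)u_\epsilon\|\le C\epsilon^{1/2}|\xi|.\tag{10}$$
So $E\in\Sigma$. We conclude that $\Sigma$ is exactly the set of $E\in I$ where $A(E)$ is not UH.

### Step 3: bounded energies

Let $E\in\mathcal B$. Then (10) holds for all $\xi$, and gives
$$|\langle u_\epsilon,f\rangle|^2\le C|\xi|^2\epsilon\|R(E+i\epsilon)f\|^2=C|\xi|^2\operatorname{Im}\langle f,R(E+i\epsilon)f\rangle.$$
Together with (7) and (9), this yields
$$c_E|U^*f|^2\le\liminf_{\epsilon\downarrow0}\operatorname{Im}\langle f,Rf\rangle\le\limsup_{\epsilon\downarrow0}\operatorname{Im}\langle f,Rf\rangle\le C_E|U^*f|^2.$$
The singular part of the spectral measure $\mu_{f,\theta}$ is carried by the set where this limit is infinite. So it gives no mass to $\mathcal B$. Since $U^*$ has rank two, the absolutely continuous part has multiplicity exactly two almost everywhere on $\mathcal B$.

### Step 4: the rotation number

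The rotation number $\rho(E)$ is continuous. It is nondecreasing because $S>0$. By Proposition 6(iv),
$$2\pi\rho=\varphi+O(e^{-c/\delta}).\tag{11}$$

For small $\operatorname{Im}E>0$, let $\xi^u(\theta)$ be the unstable vector with second component $1$. Write $A\xi^u(\theta)=\lambda(\theta)\xi^u(\theta+\alpha)$. Then $\lambda=e^{-i\varphi}(1+O(e^{-c/\delta}))$, and
$$\mathcal L(E)=\int_\Theta\log\lambda\,d\theta$$
is holomorphic. Its real part is the Lyapunov exponent.

The imaginary part extends continuously to the real axis, with value $-2\pi\rho$. To see this, let $\operatorname{Im}E\ge0$. The affine function $t\mapsto(A_j)_{21}t+(A_j)_{22}$ has no zero in $|t|\le1$, so its argument varies there by less than $\pi$. Hence $\operatorname{Im}\mathcal L$ is the uniform limit of the continuous functions $j^{-1}\int\arg\big((A_j)_{21}+(A_j)_{22}\big)d\theta$. On the real axis, this limit defines $-2\pi\rho$.

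Differentiating the equation for $\xi^u$ and integrating over $\Theta$ gives
$$\mathcal L'=\int\operatorname{tr}\big((1-P^s)A^{-1}\partial_EA\big)d\theta=-\gamma_0\int\operatorname{tr}(MS)\,d\theta.$$
The left side of (9) is nonnegative, $\epsilon\|M\|\le C$, and $U^*$ is onto. So $\operatorname{Im}M\ge-C$. Since $S>0$, it follows that
$$\int_\Theta\operatorname{Im}\langle f,R(E+i\epsilon)f\rangle\,d\theta\le C_f\big(C-\gamma_0\operatorname{Im}\mathcal L'(E+i\epsilon)\big).$$
Integrate against a nonnegative test function of $E$ and let $\epsilon\downarrow0$. As measures on $I$, we obtain
$$\int_\Theta\mu_{f,\theta}\,d\theta\le C_f\,(d\rho+dE).\tag{12}$$

Now let $\alpha$ be irrational and $E\in\Sigma$. The Lyapunov exponent of $A(E,\cdot+it)$ is $O(e^{-c/\delta})$ for $|t|\le1$. By convexity and (A), its slope at $t=0$ vanishes. Since $A(E)$ is not UH, (A) shows that its exponent is zero.

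By upper semicontinuity, $\operatorname{Re}\mathcal L(E+i\epsilon)\to0$. On the other hand, (6) gives $\operatorname{Re}\mathcal L(E+i\epsilon)\ge c\epsilon$. By Fatou's theorem, $\partial_\epsilon\operatorname{Re}\mathcal L=-\partial_E\operatorname{Im}\mathcal L\to2\pi\rho'(E)$ for almost every $E$. Hence
$$\rho'\ge c>0\quad\text{almost everywhere on }\Sigma.\tag{13}$$

### Proof of (b) and (c)

For irrational $\alpha$, the energies in $\Sigma$ where (B) does not apply form a $d\rho$-null set. By (13) this set is also Lebesgue null.

For rational $\alpha$, the trace of the monodromy is analytic in $E$, and nonconstant by (11). So $\Sigma\setminus\mathcal B$, on which this trace is $\pm2$, is countable.

In both cases $\Sigma\setminus\mathcal B$ is null for $d\rho+dE$. Step 3 now gives the first assertion of (c). The second follows from Step 3 and (12), applied to a countable dense set of $f$. In the rational case $\Theta$ is finite, so no offset is exceptional.

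For $E\in\mathcal B$, (5) and Sobolev embedding give the first assertion of (b).

Let $\alpha$ be Diophantine. For almost every $E\in\Sigma$, (B) gives a $2$-periodic vector $\xi(\theta)$ with $A\xi=e^{i\beta}\xi(\cdot+\alpha)$, $\beta\in\mathbb R$ and $Q(\xi)=1$. The vectors $\xi+\xi(\cdot+1)$ and $e^{i\pi\theta}(\xi-\xi(\cdot+1))$ are $1$-periodic and satisfy equations of the same form. On each, $Q$ is constant in $\theta$, and by the parallelogram law one of these constants is nonzero. Replace $\xi$ by that vector.

Put $\psi_\theta=U(\theta)\xi(\theta)$. Then $\psi_\theta$ and $\bar\psi_\theta$ are independent, since $Q(\xi)\ne0$. Choose $k$ with $k\cdot v_1=0$ and $k\cdot v_2=\beta$. By Proposition 6(iii), the formula
$$F\big(x,\,n\cdot(x+\theta v_1)\big)=e^{-ik\cdot x}\psi_\theta(x)$$
defines a continuous function that is $\Lambda$-periodic in its first argument. Shifting the second argument by $y$ proves (b).

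### Proof of (a)

The rotation number is constant on each component of $I\setminus\Sigma$. So (11) and $\varphi'\ge c$ give the bound on its length.

For the measure estimate we follow an argument indicated in [AFK]. First let $\alpha$ be irrational. Fix a small $\varepsilon>0$ and put $N=\lceil\delta^{-2}\rceil$. For real $E$, up to errors $O(e^{-c/\delta})$, we have
$$A_N=e^{iN\varphi\sigma_3},\qquad A_N^{-1}\partial_EA_N=iN\varphi'\sigma_3.$$
For $\delta<\delta(\varepsilon)$, (C) therefore applies to $(N\alpha,A_N)$ on the set $\mathcal G=\{E\in I:N\rho(E)\in\mathcal Q_{N\alpha}\}$. On $\mathcal G$ we have $\|A_j\|\le2$ for all $j$ and $\theta$. Since $N|\rho(I)|\ge1$, we also have $|\rho(\mathcal G)|\ge(1-2\varepsilon)|\rho(I)|$.

Let $E\in\mathcal G$ and let $E'$ be close to $E$. Apply the conjugacy at $E$ to $A_N(E')$. The result is a cocycle of rotations times a matrix that moves angles by at most $(1+C\varepsilon)N\varphi'(E)|E'-E|$. So the upper derivative of $2\pi\rho$ on $\mathcal G$ is at most $(1+C\varepsilon)\varphi'$, and
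$$2\pi|\rho(\mathcal G)|\le(1+C\varepsilon)\int_{\mathcal G}\varphi'.$$
With (11) and $\varphi'\asymp1$, this gives $|I\setminus\mathcal G|\le C\varepsilon|I|$.

For rational $\alpha$, keep the function $A$ and apply this argument with irrational frequencies $\alpha_k\to\alpha$. The set $\limsup\mathcal G_k$ has measure at least $(1-C\varepsilon)|I|$. On it, $\|A_j\|\le2$ for the frequency $\alpha$, by continuity. It therefore lies in $\Sigma$.

### Proof of (d)

Steps 1 and 2 hold on a neighborhood of $\bar I$. Take a smooth $0\le g\le1$ supported there, with $g=1$ on $I$. Insert (8) into the Helffer–Sjöstrand formula. The holomorphic term drops out, leaving
$$g(H)=\frac1\pi\int\bar\partial\tilde g\;UMU^\sharp\,d^2E,$$
where $\tilde g$ is an almost analytic extension of $g$. The integrand has rank at most two, and the integral converges by (7).

Put $m_j=1_{\mathcal S_j}\cosh(2b\delta x_\perp)$. By Proposition 6(ii) and (3), $\operatorname{tr}(m_jg(H)m_j)\le C$ uniformly in $j$. In particular $\|m_jg(H)\|\le C$. The standard Combes–Thomas bound gives $\|1_{\mathcal S_j}g(H)1_{\mathcal S_k}\|\le C(1+|j-k|)^{-4}$. By Cauchy–Schwarz,
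$$\|m_j^{1/2}g(H)1_{\mathcal S_k}\|\le C(1+|j-k|)^{-2}.$$
Schur's test now proves the first assertion.

The trace bound also gives $\|1_{|x_\parallel|\le L}1_I(H)\|_{HS}^2\le C(L+1)$. If $\psi$ has bounded spectral density, Plancherel's theorem then gives, as in [L],
$$\int_{\mathbb R}\|1_{|x_\parallel|\le L}e^{-itH}\psi\|^2dt\le C_\psi(L+1).$$
Take $L=\beta T$. Such $\psi$ are dense in the absolutely continuous subspace, so (d) follows. ∎

## 5. Proof of Theorem 1(e)

We use the averaging criterion of Moser and Pöschel [MP]. A cocycle $\pm(1+\lambda Z(\theta)+o(\lambda))$ is UH for small $\lambda\ne0$ if the mean $[Z]$ has real nonzero eigenvalues. Indeed, by unique ergodicity, a large fixed iterate then strictly preserves a constant cone.

For an open interval $I'\subset I$, the set of $Y$ with $I'\not\subset\Sigma$ is open. By Baire's theorem it suffices to show that it is dense.

Suppose $I'\subset\Sigma$ for some $Y$. By (13) there is $E\in I'$ with $2\rho(E)\in\mathbb Z+\alpha\mathbb Z$. By (D), $A(E)$ is conjugate to a constant, which is not hyperbolic. After a further conjugation by rotations $e^{i\pi k\theta\sigma_3}$, its real form is $\pm\begin{pmatrix}1&t\\0&1\end{pmatrix}$. Let $B$ be the full conjugacy.

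We claim that $t=0$. Changing $E$ to $E+\lambda$ multiplies this matrix by $1+\lambda Z+O(\lambda^2)$, and $[Z_{21}]\ne0$ because $S>0$. Conjugation by $\operatorname{diag}(|\lambda|^{1/4},|\lambda|^{-1/4})$ gives
$$\pm\left(1+|\lambda|^{1/2}\begin{pmatrix}0&t\\ \operatorname{sgn}(\lambda)Z_{21}&0\end{pmatrix}+O(\lambda)\right).$$
If $t\ne0$, this is UH for one sign of $\lambda$, contradicting $I'\subset\Sigma$.

Since $t=0$, the matrix $B(\theta)^{-1}B(\theta+1)$ is invariant under the shift by $\alpha$, hence constant. Its square is $1$, so it equals $\pm1$. The frame $\hat U_\theta=U(\theta)B(\theta)=(\psi_\theta,\bar\psi_\theta)$ therefore satisfies
$$T_{v_1}\hat U_\theta=\pm\hat U_{\theta+1},\qquad T_{v_2}\hat U_\theta=\pm\hat U_{\theta+\alpha},\qquad G_+-G_-=i\gamma_0\hat U\sigma_3\hat U^*.$$
In particular $\psi_\theta(x)^2=F(x,n\cdot(x+\theta v_1))$, with $F$ periodic in its first argument and exponentially decaying in its second.

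Now replace $Y$ by $Y+\lambda Y_1$, keeping $E$ and $B$ fixed. Let $V_1=\delta Y_1(x,\zeta)$ be the derivative of the potential. The conjugated cocycle becomes $\pm(1+\lambda Z+O(\lambda^2))$. We compute $[Z]$.

The $\lambda$-derivative of the frame solves $(H_\theta-E)\dot U_\theta=-V_1\hat U_\theta$ in $wH^2$. Let $1_\theta$ be the indicator of $\{\tau\cdot(x+\theta v_1)>0\}$. Then
$$\dot U_\theta=-G_+1_\theta V_1\hat U_\theta-G_-(1-1_\theta)V_1\hat U_\theta+\hat U_\theta C(\theta)$$
for a continuous periodic matrix $C$. Apply $T_{v_2}$, and compare with
$$T_{v_2}\dot U_\theta=\pm\big(\dot U_{\theta+\alpha}+\hat U_{\theta+\alpha}Z(\theta)\big).$$
With $D_\theta=\{-d<\tau\cdot(x+\theta v_1)\le0\}$, this gives
$$Z(\theta-\alpha)=C(\theta-\alpha)-C(\theta)-i\gamma_0\sigma_3\int_{D_\theta}V_1\,\hat U_\theta(x)^*\hat U_\theta(x)\,dx.$$

The set $\{0\le\theta<1,\ x\in D_\theta\}$ is a fundamental domain for the action of $\Lambda$ on $x$ at fixed $r=n\cdot(x+\theta v_1)$. Hence
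$$[Z]=\frac{-i\gamma_0\sigma_3}{|n\cdot v_1|}\int_{(\mathbb R^2/\Lambda)\times\mathbb R}Y_1(x,\delta r)\begin{pmatrix}|F|&\bar F\\F&|F|\end{pmatrix}dx\,dr.$$

The functions $|F|$, $\operatorname{Re}F$ and $\operatorname{Im}F$ are linearly independent. Otherwise a nonzero quadratic form in $\psi_\theta,\bar\psi_\theta$ would vanish. Factoring it, a product of two nonzero solutions would vanish, contrary to unique continuation.

Since $\mathcal Y$ is dense in the real space $C_0((\mathbb R^2/\Lambda)\times\mathbb R)$, the map $Y_1\mapsto[Z]$ is onto $\mathfrak{su}(1,1)$. Choose $Y_1$ so that $[Z]$ has real nonzero eigenvalues. Then $E\notin\Sigma$ for all small $\lambda\ne0$, which proves density. ∎

## 6. Proof of Theorem 2

Put $w=\cosh(a\delta x_\perp)$, and let $|\operatorname{Re}z|\le\mu$ and $|\operatorname{Im}z|\le a\min|c_j|/3$. We work with the wall $\tilde\kappa=\kappa+\kappa_1$. Here $o(1)$ refers to $\delta+\|\kappa_1\|_{\mathcal K}\to0$. The index $\sigma$ runs over the signs of the $p$ Dirac points, and
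$$g_\sigma=\delta^{1/2}\chi(\delta x_\perp)\Psi_\sigma$$
is the leading two-scale state for the wall $\kappa$.

### Step 1: existence

Since $\langle W|\phi_j|^2\rangle=0$, the implicit function theorem gives
$$\phi_j^E=e^{i\xi_jx_\perp}\big(\phi_j+O_{C^1}(\delta)\big),\qquad \xi_j=\delta z/c_j+O(\delta^2).$$
These are holomorphic in $z$. The bracket has quasi-momentum $k_j$, and $\xi_j$ is real for real $z$. Put
$$h_j=\delta^{-1/2}(H-E)\,\omega_j\phi_j^E=\delta^{1/2}\big[-2\omega_j'\partial_\perp-\delta\omega_j''+(\tilde\kappa-\epsilon_j)\omega_jW\big]\phi_j^E.$$
For small $a$, the $h_j$ are bounded in $w^{-1}L^2$. On $w^{-1}H^2\oplus\mathbb C^m\oplus\mathbb C^p$ define
$$\mathcal P_\delta(u_0,\beta,\gamma)=\Big(\delta^{-1}(H-E)u_0+\sum_j\beta_jh_j+\sum_\sigma\gamma_\sigma g_\sigma,\ \big(\langle g_\sigma,u_0\rangle\big)_\sigma\Big).$$

For $\kappa_1=0$, (2) shows that this has a block diagonal limit in the sense of Lemma 4. Each Dirac block is $\mathcal D-z$ bordered by its zero mode. It is invertible for $|z|<\mu_1$, and remains so with the weight when $a$ is small. The $k_j$ block is
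$$(\mathbf u,\beta)\mapsto(-ic_j\partial_\zeta-z)\big(\mathbf u+\beta\omega_je^{iz\zeta/c_j}\big).$$
It is bijective, as one sees by integrating from the end where $\omega_j$ vanishes.

Lemma 4 and a Neumann series in $\kappa_1$ show that $\mathcal P_\delta$ is uniformly invertible. Its solution with data $(0,e)$ has
$$u_0=\sum_\sigma e_\sigma g_\sigma+o(1)|e|,\qquad \gamma=\mathsf E(z)e,\qquad\mathsf E(z)=z+o(1),\tag{14}$$
where $\mathsf E$ is a holomorphic $p\times p$ matrix.

The outgoing solutions (1) correspond exactly to $\ker\mathsf E(z)$. The resonances are thus the zeros of $\det\mathsf E$, and we count them with their order. By Rouché's theorem there are $p$ of them, all at $z=o(1)$.

If $\operatorname{Im}z>0$, then $\operatorname{Im}\xi_j$ has the sign of $c_j$, so outgoing solutions lie in $H^2$. Self-adjointness excludes this. Hence $\operatorname{Im}E\le0$.

### Step 2: the width

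Evaluate the slow functions $\tilde\kappa,\omega_j,\chi$ at $\delta n\cdot(x+\theta v_1)$ throughout $\mathcal P_\delta$, without conjugating $\chi$ in the last component. The resulting operator is holomorphic and uniformly invertible for $|\theta|<r/\delta$.

Let $\beta_{j\sigma}(\theta)$ be the coefficient $\beta_j$ of the solution whose datum $e$ is the $\sigma$-th basis vector. Applying $T_{v_1}$ and using uniqueness gives
$$\beta_{j\sigma}(\theta+1)=e^{i(k_j+\xi_jn-\sigma K)\cdot v_1}\beta_{j\sigma}(\theta).$$
The points $k_j$ and $\sigma K$ are distinct, and $(k_j-\sigma K)\cdot v_2\in2\pi\mathbb Z$. So $(k_j-\sigma K)\cdot v_1\notin2\pi\mathbb Z$. Lemma 5 gives $\beta_{j\sigma}(0)=O(e^{-c/\delta})$.

At a resonance, $(H-E)u_0=-\delta\sum\beta_jh_j$, and $\|u_0\|\asymp|e|$ by (14). Therefore
$$\|(H-E)u_0\|\le e^{-c/\delta}\|u_0\|.$$
Self-adjointness gives $|\operatorname{Im}E|\le e^{-c/\delta}$, and the same bound with $E$ replaced by $\operatorname{Re}E$. Duhamel's formula completes the proof of (a).

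### Step 3: eigenvalues are the real resonances

Let $u$ be an outgoing solution at a real energy. The flux $2\operatorname{Im}\int_{x_\perp=r}\bar u\,\partial_\perp u$ does not depend on $r$. Its mean as $r\to\pm\infty$ is $\delta\sum_{\epsilon_j=\pm1}(c_j+O(\delta))|\beta_j|^2$. One of these numbers is nonnegative and the other is nonpositive. So $\beta=0$, and $u$ is an eigenfunction in $w^{-1}H^2$.

Conversely, suppose $E\in I$ is not a resonance. Then $\mathsf E(z)$ is invertible, so every $f\in w^{-1}L^2$ equals $(H-E)u$ for some $u$ of the form (1). This $u$ has uniformly bounded local $H^2$ norms. If $\psi\in H^2$ and $H\psi=E\psi$, Green's formula gives $\langle\psi,f\rangle=0$. Hence $\psi=0$.

### Step 4: the condition on $W$

Put $N_{\phi,\psi}(r)=\int_{x_\perp=r}W\bar\phi\psi$. We require:

**(G)** $N_{\phi,\Psi}\not\equiv0$ for all nonzero $\phi\in\operatorname{span}(\phi_j)$ and $\Psi\in\operatorname{span}(\Psi_\sigma)$.

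The $\Psi_\sigma$ depend on $W$ only through $\operatorname{sgn}\vartheta$, so locally we may regard them as fixed. By compactness of the unit spheres, (G) is an open condition.

It is also dense. By unique continuation, each product $\bar\phi\Psi$ is nonzero somewhere. By compactness, there are finitely many points $x_i$ such that each product is nonzero at one of them. Move these points slightly, so that the closed lines $\pm x_i+\mathbb R\tau$ in $\mathbb R^2/\Lambda$ are distinct. An odd periodic sum $W_1$ of narrow bumps at the $\pm x_i$ then satisfies (G).

The $\lambda\in\mathbb C$ for which $W+\lambda W_1$ violates (G) form an algebraic set, being the projection of a subvariety of $\mathbb C\times\mathbb P^{m-1}\times\mathbb P^{p-1}$. This set omits all large $\lambda$, so it is finite. This proves density.

Assume (G). By compactness, $\int_{-L}^L|N_{\phi,\Psi}|\ge c$ for some $L$ and all unit $\phi,\Psi$. Since $T_{v_1}$ acts unitarily on both spans, the same holds on every translate of $[-L,L]$ by a multiple of $n\cdot v_1$. Hence
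$$\int\delta\chi(\delta r)\,|N_{\phi,\Psi}(r)|\,dr\ge c\quad\text{for all unit }\phi,\Psi.\tag{15}$$

### Step 5: generic absence of eigenvalues

We use a Fermi golden rule argument in the spirit of [AHS]. Let $\mathsf n(\kappa_1)\le p$ be the number of eigenvalues in $I$, with multiplicity.

By Step 3 and (14), normalized eigenfunctions have the form $u_0(z,\kappa_1,e)$ with $e$ bounded and $z=o(1)$. Along a convergent sequence of walls, a subsequence of them therefore converges in $w^{-1}H^2$. So $\mathsf n$ is upper semicontinuous, and $\{\mathsf n=0\}$ is open.

Suppose this set is not dense. In an open set where $\mathsf n\ge1$, choose a wall that minimizes $\mathsf n$. Then $\mathsf n$ is constant near this wall. Let $E$ be one of its eigenvalues, $Z_0$ the eigenspace, and $\mathcal N$ the space of solutions of $H\phi=E\phi$ in $wH^2$.

Perturb the wall by $\lambda\kappa_2$, with $\kappa_2\in\mathcal K$, and put $V_1=\delta\kappa_2(\delta x_\perp)W$. Since $\mathsf n$ is constant, along a sequence $\lambda\to0$ there are eigenpairs $(E_\lambda,\psi_\lambda)$ whose limits $(E,\psi)$ run through a basis of $Z_0$. For $\phi\in\mathcal N$,
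$$(E_\lambda-E)\langle\phi,\psi_\lambda\rangle=\lambda\langle\phi,V_1\psi_\lambda\rangle.$$
Taking $\phi=\psi$ gives $E_\lambda-E=O(\lambda)$. Taking $\phi\perp Z_0$ then gives $\langle\phi,V_1\psi\rangle=0$. Since $\mathcal K$ contains all translates of a Gaussian, we conclude that
$$N_{\phi,\psi}\equiv0\quad\text{for all }\psi\in Z_0\text{ and all }\phi\in\mathcal N\text{ with }\phi\perp Z_0.\tag{16}$$

We now contradict (16). First, $m$ is even. Along the circle of quasi-momenta, the number of bands below $E_\star$ changes by $\pm1$ at each $k_j$ and is unchanged across a Dirac point.

Since $\mathcal P_\delta$ is invertible, $H-E:w^{-1}H^2\to w^{-1}L^2$ has index $-m$. Its kernel is $Z_0$, and its cokernel is dual to $\mathcal N$. Thus
$$\dim\mathcal N=m+\dim Z_0\ge3>p.$$
We can therefore choose $\phi\in\mathcal N$, with $\|\phi/w\|=1$, orthogonal to the $p$-dimensional space of all $u_0$ in (14). That space contains $Z_0$.

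Apply Lemma 3 to $\phi/w$, with $s=\log\cosh aX_\perp$. At $z=0$ the limit operator is Fredholm. Its kernel consists of $e^{-s}$ times the Dirac zero modes and the constants in the $k_j$ blocks. Hence, up to $o(1)$ in $wL^2$, the solution $\phi$ is a combination of the $g_\sigma$ and the $\delta^{1/2}\phi_j$. By orthogonality and (14), the coefficients of the $g_\sigma$ are $o(1)$. So
$$\phi=\delta^{1/2}\phi^0+o(1)\ \text{ in }wL^2,\qquad \phi^0\in\operatorname{span}(\phi_j),\quad\langle|\phi^0|^2\rangle\asymp1.$$

By (14), a normalized $\psi\in Z_0$ equals $\delta^{1/2}\chi(\delta x_\perp)\Psi+o(1)$ in $w^{-1}L^2$, with $\Psi$ a unit vector. Now $\|N_{f,g}\|_{L^1}\le C\|f/w\|\|wg\|$ for all $f,g$. So (15) gives $\|N_{\phi,\psi}\|_{L^1}\ge c-o(1)>0$, contradicting (16).

Thus $\{\mathsf n=0\}$ is open and dense. By Step 3, the resonances of these walls are not real. This proves (b). ∎

## References

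[AFK] A. Avila, B. Fayad, R. Krikorian, *A KAM scheme for SL(2,R) cocycles with Liouvillean frequencies*, Geom. Funct. Anal. 21 (2011).

[AHS] S. Agmon, I. Herbst, E. Skibsted, *Perturbation of embedded eigenvalues in the generalized N-body problem*, Comm. Math. Phys. 122 (1989).

[AK] A. Avila, R. Krikorian, *Monotonic cocycles*, Invent. Math. 202 (2015).

[Av] A. Avila, *Global theory of one-frequency Schrödinger operators*, Acta Math. 215 (2015).

[AW] P. Amenoagbadji, M. I. Weinstein, *Continuum honeycomb Schrödinger operators with incommensurate line defects*, arXiv:2604.16712.

[BW] A. Bols, A. H. Werner, *Absolutely continuous edge spectrum of Hall insulators on the lattice*, Ann. Henri Poincaré 23 (2022).

[D] A. Drouot, *Characterization of edge states in perturbed honeycomb structures*, Pure Appl. Anal. 1 (2019).

[DS] P. Deift, B. Simon, *Almost periodic Schrödinger operators III*, Comm. Math. Phys. 90 (1983).

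[DW] A. Drouot, M. I. Weinstein, *Edge states and the valley Hall effect*, Adv. Math. 368 (2020).

[El] L. H. Eliasson, *Floquet solutions for the 1-dimensional quasi-periodic Schrödinger equation*, Comm. Math. Phys. 146 (1992).

[FLW1] C. L. Fefferman, J. P. Lee-Thorp, M. I. Weinstein, *Edge states in honeycomb structures*, Ann. PDE 2 (2016); arXiv:1506.06111.

[FLW2] C. L. Fefferman, J. P. Lee-Thorp, M. I. Weinstein, *Honeycomb Schrödinger operators in the strong binding regime*, Comm. Pure Appl. Math. 71 (2018).

[G] D. Gontier, *Spectral properties of periodic systems cut at an angle*, C. R. Math. 359 (2021).

[HK] R. Hempel, M. Kohlmann, *Spectral properties of grain boundaries at small angles of rotation*, J. Spectr. Theory 1 (2011).

[HY] X. Hou, J. You, *Almost reducibility and non-perturbative reducibility of quasi-periodic linear systems*, Invent. Math. 190 (2012).

[Kr] R. Krikorian, *Reducibility, differentiable rigidity and Lyapunov exponents for quasi-periodic cocycles on T×SL(2,R)*, arXiv:math/0402333.

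[L] Y. Last, *Quantum dynamics and decompositions of singular continuous spectra*, J. Funct. Anal. 142 (1996).

[MP] J. Moser, J. Pöschel, *An extension of a result by Dinaburg and Sinai on quasi-periodic potentials*, Comment. Math. Helv. 59 (1984).

[QZ] J. Qiu, H. Zhang, *On the bifurcation of a Dirac point in a photonic waveguide without band gap opening*, arXiv:2310.17964.

[YZ] J. You, Q. Zhou, *Embedding of analytic quasi-periodic cocycles into analytic quasi-periodic linear systems and its applications*, Comm. Math. Phys. 323 (2013); arXiv:1202.2911.
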